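# Peano's theorem for backward SDEs, and quadratic systems without the Markov property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-dimensional backward stochastic differential equation (BSDE) with square-integrable data and a continuous driver of linear growth has a strong solution, in any filtration. We also prove global existence for non-Markovian quadratic systems under one-sided bounds in positively spanning directions, with no smallness assumption and no regularity beyond continuity. Both results rest on a new compactness theorem for adapted processes. As applications we obtain Nash equilibria in path-dependent stochastic differential games, and incomplete-market equilibria for arbitrary bounded endowments. Finally, we show that a Markovian BSDE with a continuous driver can be solvable although its Pseudo-PDE has no decoupled mild solution.

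## 1. Introduction

Barrasso and Russo [BR] solve the equation $a(u)+f(\cdot,\cdot,u,\Gamma(u)^{1/2})=0$, for a general Markov generator $a$, through a BSDE. Their motivation is that comparison theorems, and hence viscosity methods, are unavailable. They formulate their solution concept under a growth condition alone, but prove existence only for Lipschitz $f$.

The same obstacle arises for every system

$$Y_t=\xi+\int_t^T f(s,Y_s,Z_s)\,ds-\int_t^T Z_s\,dW_s,\qquad Y_t\in\mathbb R^n. \tag{1.1}$$

Without comparison, contraction or PDE smoothing, there has been no general way to make approximate solutions converge. This paper provides one.

### 1.1 Previous results

**Continuous drivers.** Pardoux and Peng [PP] solved (1.1) for Lipschitz $f$. For $n=1$, Lepeltier and San Martín [LS] used comparison to show that continuity and linear growth suffice. For $n\ge2$ the known results are of four kinds.

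- Existence under Osgood-type or monotonicity conditions, for example [H].
- Existence in the Markovian case, under a domination condition on the transition laws [HLP]. Recent work still uses this framework [IH].
- Weak solutions on an enlarged space, for drivers independent of $z$ [BER] or affine in $z$ [BRF].
- Existence for Baire-generic drivers [BMO].

To my knowledge, strong existence was open even for bounded continuous drivers independent of $z$.

**Quadratic drivers.** The scalar case is due to Kobylanski [Ko] and, for unbounded $\xi$, to Briand and Hu [BH]. Peng [Pe] posed the problem for systems, and some structure is necessary [FR]. Xing and Žitković [XZ] solved a large class of *Markovian* systems, assuming a nondegenerate forward diffusion and locally Hölder terminal data.

The general non-Markovian results need small data [Te], or projectable, diagonal, triangular or weakly interacting structure [CN, HT, JZ, FHT1, FHT2]. Very recently, Wang [W] addressed a question of Jackson [J]. Wang proved existence for all bounded $\xi$ when $n=2$, $W$ is one-dimensional, and

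$$f^i(z)=z^i(z^1+z^2)-\tfrac12\alpha_i(z^i)^2. \tag{1.2}$$

### 1.2 New results

Let $(\Omega,\mathcal F,(\mathcal F_t)_{t\le T},P)$ satisfy the usual conditions, and write $E_t=E[\,\cdot\mid\mathcal F_t]$. Let $\mathbb L^2$ denote progressive processes that are square integrable for $dt\otimes dP$. Let $\mathcal M^2$ be the space of $\mathbb R^n$-valued square-integrable càdlàg martingales null at $0$, and put $\langle M\rangle=\sum_i\langle M^i\rangle$.

Fix a separable Hilbert space $H$ and a map $\Lambda:\mathcal M^2\to\mathbb L^2(H)$ such that

$$\Lambda(0)=0,\qquad |\Lambda(M)_t-\Lambda(N)_t|^2\,dt\le d\langle M-N\rangle_t. \tag{1.3}$$

One example is the integrand of $M$ against a Brownian motion or a compensated Poisson measure. Another, by the Kunita–Watanabe inequality, is the choice $\Lambda(M)^i=(d\langle M^i\rangle/dt)^{1/2}$ of [BR].

A *driver* is a map $f:[0,T]\times\Omega\times\mathbb R^n\times H\to\mathbb R^n$ that is measurable for the product of the progressive and Borel $\sigma$-fields. Terminal values are $\mathcal F_T$-measurable.

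**Theorem A.** *Let $\xi\in L^2$ and $|f(t,y,z)|\le\alpha_t+C(|y|+|z|)$ with $\alpha\in\mathbb L^2$. If $f$ is continuous in $(y,z)$, there exist $M\in\mathcal M^2$ and an adapted càdlàg process $Y$, with $E\sup_t|Y_t|^2<\infty$, such that*

$$Y_t=\xi+\int_t^T f(s,Y_s,\Lambda(M)_s)\,ds-(M_T-M_t). \tag{1.4}$$

*If $f$ is only measurable, the same holds with the integrand replaced by some $g\in\mathbb L^2$ satisfying*

$$g_t\in\bigcap_{\delta>0}\overline{\operatorname{conv}}\,f\big(t,B_\delta(Y_t,\Lambda(M)_t)\big)\qquad dt\otimes dP\text{-a.e.}, \tag{1.5}$$

*where $B_\delta(x)$ is the ball of radius $\delta$ about $x$.*

For the next theorem, the filtration is the augmented filtration of a $d$-dimensional Brownian motion $W$, and $z\in\mathbb R^{n\times d}$ has rows $z^i$. Put

$$\|Z\|_{\rm BMO}^2=\sup_\tau\Big\|E_\tau\int_\tau^T|Z_t|^2dt\Big\|_\infty,$$

where $\tau$ ranges over stopping times. Vectors $a_1,\dots,a_J$ *positively span* $\mathbb R^n$ if every vector is a nonnegative combination of them. Equivalently, for some $\kappa>0$,

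$$|y|\le\kappa\max_j a_j\cdot y\qquad\text{for all }y\in\mathbb R^n. \tag{1.6}$$

**Theorem B.** *Let $a_1,\dots,a_J$ positively span $\mathbb R^n$, and let $f$ be continuous in $(y,z)$. Let $\ell\ge0$ be progressive with $\int_0^T\ell_t\,dt\in L^\infty$.*

*(i) Suppose that $\xi$ is bounded and, for every $j$,*

$$a_j\cdot f(t,y,z)\le \ell_t+C|y|+C\,|a_j^\top z|\,|z|.$$

*Then (1.1) has a solution with $Y$ bounded and $Z\in{\rm BMO}$.*

*(ii) Suppose that, for every $j$, $Ee^{a_j\cdot\xi}<\infty$ and*

$$a_j\cdot f(t,y,z)\le \ell_t+\tfrac12|a_j^\top z|^2.$$

*Then (1.1) has a solution with $\int_0^T|Z_t|^2dt<\infty$ a.s. and $a_j\cdot Y_t\le K+\log E_te^{a_j\cdot\xi}$ for a constant $K$.*

These are essentially the conditions (wAB) and (AB) of [XZ], where they serve to give a priori bounds. Theorem B shows that they alone give existence, with arbitrary path dependence.

Taking the vectors $\pm e_i$, part (i) covers every continuous driver with $|f^i|\le C(1+|y|+|z^i||z|)$, for all $n$ and $d$. This includes (1.2). Theorem B does not contain all earlier results, such as those for small data. Uniqueness fails in general, by the usual ODE examples and by [W].

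Both theorems follow from one principle. Let $D\subset[0,T]$ be countable. Call a set $\mathcal A$ of adapted $\mathbb R^n$-valued processes $(Y_t)_{t\in D}$ **stable** if, for all $Y,Y'\in\mathcal A$, $t\in D$ and $B\in\mathcal F_t$, some $Y''\in\mathcal A$ satisfies

$$Y''_s=1_BY_s+1_{B^c}Y'_s\quad\text{a.s., for all } s\ge t. \tag{1.7}$$

Nothing is required of $Y''$ before time $t$.

**Theorem C.** *Let $\mathcal A_1\supset\mathcal A_2\supset\cdots$ be nonempty stable sets. Suppose that $\{Y_t:Y\in\mathcal A_1\}$ is bounded in probability for each $t\in D$. Then there are $Y^k\in\mathcal A_k$ such that $Y^k_t$ converges in probability for every $t\in D$.*

The convergence holds on the original space and uses no convex combinations. This is what lets us pass to the limit in a nonlinear equation.

Section 6 gives the applications to equilibria. The last theorem shows that the deterministic counterpart of Theorem A is false.

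**Theorem D.** *In the framework of [BR], there exist a Markov process, a square-integrable terminal condition and a bounded scalar driver, continuous in $(y,z)$, with the following property. The BSDE has a solution for every starting point, but the Pseudo-PDE has no decoupled mild solution.*

**Sources of the ideas.** The proof of Theorem C combines random subsequences [KS] with the Mittag-Leffler argument for inverse limits. Shrinking sets of continuation values until they are self-consistent is an idea from stochastic games [MP], and a convex version appears in [W]. Lemma 5.1 is a variant of the iterated exponentials of [BF]. Theorem D is modelled on Tsirelson's equation [Ts].

## 2. Proof of Theorem C

We use the following fact [KS, Lemma 2].

> **(RS)** Let $\eta_k$ be $\mathcal G$-measurable random vectors in $\mathbb R^n$ with $\liminf_k|\eta_k|<\infty$ a.s. Then there are $\mathcal G$-measurable random indices $N_1<N_2<\cdots$ such that $\eta_{N_k}$ converges a.s.

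By Fatou's lemma, (RS) applies to every sequence that is bounded in probability.

### Step 1. Reduction to separable spaces

Let $\mathcal C_0$ contain one element of each $\mathcal A_k$. We fix a version of each process when it is selected.

Given a countable set $\mathcal C_r\subset\mathcal A_1$, let $\mathcal B_t^r$ be the countable algebra generated by the events $\{Y_t\in O\}$, where $Y\in\mathcal C_r$ and $O$ is a rational box. Form $\mathcal C_{r+1}$ by adding one $Y''\in\mathcal A_k$ satisfying (1.7) for each choice of $k$, $t\in D$, $B\in\mathcal B^r_t$ and $Y,Y'\in\mathcal C_r\cap\mathcal A_k$.

Put $\mathcal B_t=\bigcup_r\mathcal B^r_t$ and replace $\mathcal A_k$ by $\mathcal A_k\cap\bigcup_r\mathcal C_r$. These sets are still nonempty and decreasing. They have property (1.7) for $B$ in the countable algebra $\mathcal B_t$, and each $Y_t$ is $\sigma(\mathcal B_t)$-measurable.

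For finite $I\subset D$, define

$$\mathbb E_I=\prod_{t\in I}L^0(\sigma(\mathcal B_t);\mathbb R^n),\qquad d_I(q,q')=\sum_{t\in I}E\big[1\wedge|q_t-q'_t|\big].$$

This is a complete separable metric space. Call $Q\subset\mathbb E_I$ **good** if it is nonempty, is bounded in probability, and has property (1.7) for $s,t\in I$ and $B\in\mathcal B_t$.

By induction, a good set also allows pasting along any finite partition of $\Omega$ into sets of $\mathcal B_t$. The restriction of a good set to a smaller set of times is good.

### Step 2. Decreasing intersections

**Lemma 2.1.** *If $Q_1\supset Q_2\supset\cdots$ are good subsets of $\mathbb E_I$, then $Q_\infty=\bigcap_k\overline{Q_k}$ is good. In particular, the closure of a good set is good.*

*Proof.* Write $I=\{t_1<\dots<t_r\}$. We prove the following statement by induction on $i=0,\dots,r$.

> $(\ast_i)$ Suppose that $q^k\in Q_k$ and that $q^k_{t_j}\to\eta_j$ in probability for all $j>i$. Then some $q\in Q_\infty$ has $q_{t_j}=\eta_j$ for all $j>i$.

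For $i=0$, the sequence $q^k$ converges, and its limit lies in every $\overline{Q_k}$.

Let $i\ge1$. After passing to a subsequence, which preserves $q^k\in Q_k$, we may assume that the given convergences hold a.s. By (RS), there are $\sigma(\mathcal B_{t_i})$-measurable indices $N_k\ge k$ such that $q^{N_k}_{t_i}$ converges a.s. to some $\eta_i$.

Choose indices $N'_k\ge k$ taking finitely many values, with level sets in $\mathcal B_{t_i}$, such that $P(N_k'\ne N_k)\le2^{-k}$. All $q^l$ with $l\ge k$ belong to $Q_k$. Pasting them at time $t_i$ gives $\tilde q^k\in Q_k$ with

$$\tilde q^k_{t_j}=q^{N'_k}_{t_j}\qquad\text{for all } j\ge i.$$

By Borel–Cantelli, $\tilde q^k_{t_j}\to\eta_j$ a.s. for all $j\ge i$. Applying $(\ast_{i-1})$ to $(\tilde q^k)$ proves $(\ast_i)$.

Statement $(\ast_r)$ shows that $Q_\infty$ is nonempty, and boundedness in probability passes to closures. It remains to check (1.7). Let $q,q'\in Q_\infty$ and $B\in\mathcal B_{t_i}$. Choose elements of $Q_k$ converging to $q$ and to $q'$, and paste them along $B$ at time $t_i$. The resulting elements of $Q_k$ converge to $1_Bq_{t_j}+1_{B^c}q'_{t_j}$ at every $t_j\ge t_i$. Now apply $(\ast_{i-1})$. ∎

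### Step 3. A minimal system

Choose finite sets $I_m\uparrow D$, and let $p_m:\mathbb E_{I_{m+1}}\to\mathbb E_{I_m}$ be the restriction map. By Lemma 2.1, the sets

$$P_m=\bigcap_k\overline{\mathcal A_k|_{I_m}}$$

are closed and good. By continuity, $p_m(P_{m+1})\subset P_m$.

Consider all sequences $(Q_m)$ of closed good sets with $Q_m\subset P_m$ and $p_m(Q_{m+1})\subset Q_m$, ordered by termwise inclusion. In a separable metric space, any intersection of closed sets equals a countable subintersection. Hence the intersection of a chain of closed good sets is the intersection of a decreasing sequence, and it is good by Lemma 2.1. Zorn's lemma therefore gives a minimal sequence $(Q_m)$.

The sets $Q'_m=\overline{p_m(Q_{m+1})}\subset Q_m$ are closed and good, and

$$p_m(Q'_{m+1})\subset p_m(Q_{m+1})\subset Q'_m.$$

By minimality, $Q'_m=Q_m$. That is, $p_m(Q_{m+1})$ is dense in $Q_m$ for every $m$.

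### Step 4. Conclusion

By density, choose $q^m\in Q_m$ successively so that $d_{I_m}(p_mq^{m+1},q^m)<2^{-m}$. Since $q^m\in P_m$, there is $Y^m\in\mathcal A_m$ with $d_{I_m}(Y^m|_{I_m},q^m)<2^{-m}$. For each $t\in D$, the sequence $(Y^m_t)_m$ is then Cauchy in probability. ∎

## 3. Approximation with a random index

From now on, $D_m=\{iT2^{-m}:0\le i\le2^m\}$ and $D=\bigcup_mD_m$.

### 3.1 Lipschitz equations

For $\eta\in L^2$ and $g\in\mathbb L^2$, let $Y_t=E_t[\eta+\int_t^Tg_s\,ds]$ and $M_t=Y_t-Y_0+\int_0^tg_s\,ds$. Itô's formula gives, for every $\beta$,

$$e^{\beta t}|Y_t|^2+E_t\!\int_t^T\! e^{\beta s}\big(\beta|Y_s|^2ds+d\langle M\rangle_s\big)
=E_t\Big[e^{\beta T}|\eta|^2+2\!\int_t^T\! e^{\beta s}Y_s\cdot g_s\,ds\Big]. \tag{3.1}$$

**Lemma 3.1.** *Let $\xi\in L^2$. For a bounded, uniformly Lipschitz driver, (1.4) has a unique square-integrable solution. If two such drivers coincide on $(t,T]\times B$, with $B\in\mathcal F_t$, then their solutions $Y$ coincide on $[t,T]\times B$.*

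*Proof.* Write $\|g\|_\beta^2=E\int_0^Te^{\beta s}|g_s|^2ds$, and let $\delta$ denote differences. For two integrands with the same terminal value, (3.1) and (1.3) give

$$\|\delta Y\|_\beta^2+\|\delta\Lambda\|_\beta^2\le(\beta-1)^{-1}\|\delta g\|_\beta^2.$$

So $g\mapsto f(\cdot,Y,\Lambda(M))$ is a contraction for large $\beta$.

For the second claim, let $L$ be a common Lipschitz constant. On $(t,T]\times B$,

$$2\,\delta Y\cdot\delta g\le(2L+L^2)|\delta Y|^2+|\delta\Lambda|^2.$$

Apply (3.1) to the differences at any time $s\ge t$, with $\beta=2L+L^2$, and multiply by $1_B$. This gives $1_B\,\delta Y_s=0$. ∎

### 3.2 The approximating drivers

Write $x=(y,z)\in\mathbb X=\mathbb R^n\times H$. Under the hypotheses of either Theorem A or Theorem B,

$$|f(t,x)|\le\alpha_t+K(1+|x|^2)$$

for a constant $K$ and a finite progressive process $\alpha$. For Theorem B this follows from (1.6).

Let $\Pi_k$ be finite-rank orthogonal projections of $\mathbb X$ converging strongly to the identity. Take $\Pi_k=\mathrm{id}$ if $\dim H<\infty$. Let $\varphi_k$ be a smooth probability density on $\Pi_k\mathbb X$ supported in the unit ball, and let $\chi(r)=1\wedge(2-r)^+$. Define

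$$f_k(t,x)=1_{\{\alpha_t\le k\}}\;\chi(|x|/k)\int f(t,\Pi_kx+k^{-2}u)\,\varphi_k(u)\,du. \tag{3.2}$$

Each $f_k$ is bounded and Lipschitz in $x$, uniformly in $(t,\omega)$. If $x_k\to x$ and $m_k\to\infty$, then $\Pi_{m_k}x_k\to x$. Hence, for every $(t,\omega)$ and $\delta>0$,

$$f_{m_k}(t,x_k)\in\overline{\operatorname{conv}}\,f(t,B_\delta(x))\qquad\text{for all large }k. \tag{3.3}$$

An *index process* is a progressive process $\nu$ taking finitely many values in $\{1,2,\dots\}$. The driver $(t,x)\mapsto f_{\nu_t}(t,x)$ is bounded and uniformly Lipschitz. Let $(Y^\nu,M^\nu)$ be the corresponding solution with terminal value $\xi$, and put

$$g^\nu_t=f_{\nu_t}(t,Y^\nu_t,\Lambda(M^\nu)_t).$$

**Proposition 3.2.** *Suppose that $\{Y^\nu_t\}_\nu$ is bounded in probability for each $t\in D$. Then there are index processes $\nu^k\ge k$ such that $Y^{\nu^k}_t$ converges in probability for every $t\in D$.*

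*Proof.* By Theorem C, it suffices to show that $\mathcal A_k=\{(Y_t^\nu)_{t\in D}:\nu\ge k\}$ is stable. Given $\nu,\nu'\ge k$ and $B\in\mathcal F_t$, let $\nu''$ equal $\nu$ on $(t,T]\times B$ and $\nu'$ elsewhere. Lemma 3.1, applied to $B$ and to $B^c$, gives

$$Y^{\nu''}_s=1_BY^\nu_s+1_{B^c}Y^{\nu'}_s\qquad\text{for } s\ge t.\qquad ∎$$

## 4. Proof of Theorem A

The drivers $f_k$ satisfy the common bound $|f_k(t,x)|\le\alpha_t+2C(1+|x|)$. By (3.1) with large $\beta$, (1.3) and Young's inequality,

$$|Y^\nu_t|^2+E_t\big[\langle M^\nu\rangle_T-\langle M^\nu\rangle_t\big]\le K\,E_t\Big[1+|\xi|^2+\int_0^T\alpha_s^2\,ds\Big], \tag{4.1}$$

with $K$ independent of $\nu$. In particular, the family $(g^\nu)$ is bounded in $\mathbb L^2$.

Take $\nu^k$ from Proposition 3.2, and write $Y^k,M^k,g^k$ for the corresponding processes. By (4.1) and dominated convergence, $Y^k_t$ converges in $L^2$ for every $t\in D$.

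Let $\delta$ denote the difference between the $k$th and $l$th terms. Let $t_i$ be the points of $D_m$, and put $h=T2^{-m}$. We have

$$\delta M_{t_{i+1}}-\delta M_{t_i}=\delta Y_{t_{i+1}}-\delta Y_{t_i}+\int_{t_i}^{t_{i+1}}\delta g_s\,ds.$$

By orthogonality of martingale increments and the Cauchy–Schwarz inequality,

$$E|\delta M_T|^2\le2\sum_iE|\delta Y_{t_{i+1}}-\delta Y_{t_i}|^2+2h\,\|\delta g\|_{\mathbb L^2}^2.$$

Let $k,l\to\infty$, and then $m\to\infty$. This shows that $M^k$ converges in $\mathcal M^2$ to some $M$. By (1.3), $\Lambda(M^k)\to\Lambda(M)$ in $\mathbb L^2$.

Similarly,

$$\sup_t|\delta Y_t|\le\max_{t\in D_m}|\delta Y_t|+2\sup_t|\delta M_t|+\Big(h\int_0^T|\delta g_s|^2ds\Big)^{1/2}.$$

By Doob's inequality, $E\sup_t|Y^k_t-Y_t|^2\to0$ for some adapted càdlàg process $Y$.

Pass to a subsequence along which $(Y^k,\Lambda(M^k))\to(Y,\Lambda(M))$ a.e. and $g^k\rightharpoonup g$ weakly in $\mathbb L^2$. In the limit,

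$$Y_t=\xi+\int_t^Tg_s\,ds-(M_T-M_t).$$

By Mazur's lemma, suitable convex combinations of the tails $\{g^l:l\ge k\}$ converge to $g$ a.e. Since $\nu^k\ge k$, property (3.3) gives (1.5). If $f$ is continuous, the set in (1.5) is the single point $f(t,Y_t,\Lambda(M)_t)$. ∎

## 5. Proof of Theorem B

With quadratic growth, the drift might concentrate on short time intervals, so convergence on $D$ is not immediately enough. We show that the one-sided bounds exclude this.

All stopping times below take values in $[0,T]$. We use two standard facts about a process $\theta$ with $\|\theta\|_{\rm BMO}\le b$ [Ka, Chapters 2 and 3].

- *Energy inequality:* $E(\int_0^T|\theta_t|^2dt)^2\le2b^4$.
- *Reverse Hölder inequality:* the exponential $\mathcal E=\mathcal E(\int\theta\,dW)$ is a martingale. There are $q>1$ and $K$, depending only on $b$, such that $E_\sigma[(\mathcal E_T/\mathcal E_\sigma)^q]\le K$ for all stopping times $\sigma$.

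### 5.1 Two estimates

For smooth $h:\mathbb R^J\to\mathbb R$ and $\zeta=(\zeta_1,\dots,\zeta_J)\in(\mathbb R^d)^J$, set

$$\mathcal L_Ch(x,\zeta)=\frac12\sum_{i,j}\partial_{ij}h(x)\,\zeta_i\cdot\zeta_j-C|\zeta|\sum_j\partial_jh(x)\,|\zeta_j|.$$

**Lemma 5.1.** *For all $J$, $C$ and $R$, there is a smooth $h$ such that $\partial_jh\ge0$ and $\mathcal L_Ch(x,\zeta)\ge|\zeta|^2$ for all $j$, all $x\in[-R,R]^J$ and all $\zeta$.*

*Proof.* By homogeneity and compactness, it suffices to obtain $\mathcal L_Ch>0$ for $\zeta\neq0$ and then multiply $h$ by a constant. For $J=1$, take $h=e^{\lambda x}$ with $\lambda>2C$.

For $J>1$, write $x=(x',x_J)$ and $\zeta=(\zeta',\zeta_J)$. By induction, choose $h_0(x')$ with nonnegative partial derivatives and $\mathcal L_{4C}h_0>0$ for $\zeta'\neq0$. Scale it so that $|\nabla h_0|\le1$ on the cube. Put

$$u(x)=x_J+h_0(x'),\qquad w=\zeta_J+\sum_{j<J}\partial_jh_0\,\zeta_j.$$

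Then

$$\mathcal L_Ce^{\lambda u}=\lambda e^{\lambda u}\Big(\frac\lambda2|w|^2+\mathcal L_Cu\Big).$$

Suppose that $w=0$ and $\zeta\ne0$. Then $|\zeta_J|\le\sum_{j<J}\partial_jh_0|\zeta_j|\le|\zeta'|$. Hence $\zeta'\ne0$, $|\zeta|\le2|\zeta'|$, and

$$\mathcal L_Cu(x,\zeta)\ge\mathcal L_{4C}h_0(x',\zeta')>0.$$

So $|w|$ is bounded away from zero on the compact set where $x\in[-R,R]^J$, $|\zeta|=1$ and $\mathcal L_Cu\le0$. Therefore $h=e^{\lambda u}$ works for large $\lambda$. ∎

Fix $C$, a process $\ell$ as in Theorem B, and a continuous adapted process $\Xi$. Let $\mathcal Y$ be the class of Itô processes $dY=-g\,dt+Z\,dW$ satisfying

$$|Y_t|\le\Xi_t,\qquad a_j\cdot g_t\le\ell_t+C|a_j^\top Z_t||Z_t|\quad\text{for all }j. \tag{5.1}$$

By (1.6), these processes satisfy

$$|g|\le K(\ell+|Z|^2). \tag{5.2}$$

For a stopping time $\sigma$, put $\sigma_R=\inf\{t\ge\sigma:\Xi_t\ge R\}\wedge T$. Write $T_R$ for this time when $\sigma=0$. The constants $K_R$ below do not depend on $Y\in\mathcal Y$ or on the stopping times.

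**Lemma 5.2.** *For $Y\in\mathcal Y$, we have $\|Z1_{(\sigma,\sigma_R]}\|_{\rm BMO}\le K_R$.*

*Proof.* Let $X^j=a_j\cdot Y$ and $\zeta_j=a_j^\top Z$. Applying (1.6) to the columns of $Z$ gives $|Z|\le\kappa|\zeta|$.

Take $h$ from Lemma 5.1 for the constant $\kappa C$ and the radius $R\max_j|a_j|$. On $(\sigma,\sigma_R]$, the process $h(X)$ is bounded. Since $\partial_jh\ge0$, its drift there is at least

$$\mathcal L_{\kappa C}h(X,\zeta)-\ell\sum_j\partial_jh(X)\ \ge\ |\zeta|^2-K_R\,\ell.$$

Given a stopping time $\rho$, integrate over $(\rho,T]\cap(\sigma,\sigma_R]$, localize the stochastic integral, and take $E_\rho$. The claim follows because $\int_0^T\ell_t\,dt$ is bounded. ∎

For $s\le t$, put

$$\gamma(s,t)=\int_s^t\ell_r\,dr+\max_{[s,t]}\Xi-\min_{[s,t]}\Xi.$$

The next lemma says that if $Y_\tau$ is close to a value already known at a slightly earlier time $\sigma$, then so is $Y_\sigma$.

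**Lemma 5.3.** *For each $R$ there are $p>1$ and $K_R$ with the following property. For $Y\in\mathcal Y$, stopping times $\sigma\le\tau$, and any $\mathcal F_\sigma$-measurable random vector $c$,*

$$1_{\{\Xi_\sigma<R\}}\,\big(1\wedge|Y_\sigma-c|\big)^p\le K_R\,E_\sigma\Big[1\wedge\big(|Y_\tau-c|+\gamma(\sigma,\tau)\big)\Big]. \tag{5.3}$$

*Proof.* Let $V$ be the variable in square brackets, and put $\tau'=\tau\wedge\sigma_{R+1}$. We work on the event $\{\Xi_\sigma<R\}$. If $V<1$, then $\tau'=\tau$, $|Y_\tau|\le R+1$ and $|c|\le R+2$. So $V=1$ on $\{|c|>R+2\}$, where (5.3) is trivial. We may therefore also restrict to $\{|c|\le R+2\}$.

Fix $j$ and set

$$\theta=C|Z|\,\frac{a_j^\top Z}{|a_j^\top Z|}\,1_{(\sigma,\tau']},\qquad\text{with }0/0=0. \tag{5.4}$$

By Lemma 5.2, $\|\theta\|_{\rm BMO}\le K_R$. Let $Q$ have density $\mathcal E(\int\theta\,dW)_T$. Under $Q$, the drift of $a_j\cdot Y$ on $(\sigma,\tau']$ is at least $-\ell$. Since $Y$ is bounded there,

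$$a_j\cdot(Y_\sigma-c)\le E^Q_\sigma\Big[a_j\cdot(Y_{\tau'}-c)+\int_\sigma^{\tau'}\ell_t\,dt\Big].$$

The last bracket is at most $K_RV$. Indeed, it is bounded by a constant, and $\tau'=\tau$ whenever $V<1$.

Let $p$ be conjugate to the reverse Hölder exponent. Since $0\le V\le1$, Hölder's inequality gives $E^Q_\sigma V\le K_R(E_\sigma V)^{1/p}$. Take the maximum over $j$ and use (1.6). ∎

### 5.2 From convergence on $D$ to strong convergence

**Proposition 5.4.** *Let $Y^k\in\mathcal Y$ converge in probability at every $t\in D$. Then, along a subsequence, $Y^k$ converges uniformly in probability, and $Z^k1_{[0,T_R]}$ converges in $\mathbb L^2$ for every $R$.*

*Proof.* Pass to a subsequence such that, a.s., $Y^k_t\to Y_t$ for all $t\in D$. We consider only $R>\Xi_0$. The events $\Omega_R=\{\max_t\Xi_t<R\}$ increase to $\Omega$, and $T_R=T$ on $\Omega_R$.

*Step 1: the limit has a càdlàg extension.* The stopped processes $Y^k_{\cdot\wedge T_R}$ are bounded by $R$. By Lemma 5.2 and (5.2), their martingale parts are square integrable and

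$$\sup_kE\int_0^{T_R}|g^k_t|\,dt<\infty.$$

Doob's upcrossing argument therefore bounds, uniformly in $k$, the expected number of upcrossings of any fixed interval by any coordinate. By Fatou's lemma, $(Y_t)_{t\in D}$ a.s. has finitely many upcrossings of each rational interval. So it has left and right limits along $D$. Let $\bar Y_t$ be the right limit, with $\bar Y_T=Y_T$. The process $\bar Y$ is adapted and càdlàg.

Take expectations in (5.3) and let $k\to\infty$. For $\sigma\le\tau$ with values in some $D_m$, and $\mathcal F_\sigma$-measurable $c$, we obtain

$$E\Big[1_{\Omega_R}\big(1\wedge|Y_\sigma-c|\big)^p\Big]\le K_R\,E\Big[1\wedge\big(|Y_\tau-c|+\gamma(\sigma,\tau)\big)\Big]. \tag{5.5}$$

For $t\in D\setminus\{T\}$, choose $\sigma=t$ and $c=\bar Y_t$, and let $\tau\downarrow t$ in $D$. This gives $Y_t=\bar Y_t$, so we may write $Y$ for $\bar Y$. By rounding stopping times up to $D_m$ and using right-continuity, (5.5) extends to all stopping times $\sigma\le\tau$.

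*Step 2: the limit is continuous.* Let $\tau>0$ be a stopping time. In a Brownian filtration there are stopping times $\sigma^m<\tau$ with $\sigma^m\uparrow\tau$, and $\mathcal F_\tau=\bigvee_m\mathcal F_{\sigma^m}$. Choose $\mathcal F_{\sigma^m}$-measurable $c_m$ converging to $Y_\tau$ in probability.

By (5.5), $Y_{\sigma^m}-c_m\to0$ in probability. Hence $Y_{\tau-}=Y_\tau$ a.s. Applying this to $\tau=\inf\{t:|Y_t-Y_{t-}|>\varepsilon\}\wedge T$ shows that $Y$ is continuous.

*Step 3: uniform convergence.* Let $t_i$ be the points of $D_m$, and put

$$V^{k,m}=1\wedge\max_i\big(|Y^k_{t_{i+1}}-Y^k_{t_i}|+\gamma(t_i,t_{i+1})\big).$$

By Step 2, $\lim_m\lim_kEV^{k,m}=0$. Apply (5.3) with $\sigma=t\in[t_i,t_{i+1}]$, $\tau=t_{i+1}$ and $c=Y^k_{t_i}$. By path continuity, on $\Omega_R$,

$$\max_i\sup_{t\in[t_i,t_{i+1}]}\big(1\wedge|Y^k_t-Y^k_{t_i}|\big)^p\le K_R\sup_tE_tV^{k,m}.$$

Doob's inequality gives $P(\sup_tE_tV^{k,m}>\varepsilon)\le EV^{k,m}/\varepsilon$. Together with convergence on the finite set $D_m$ and continuity of $Y$, this proves that $\sup_t|Y^k_t-Y_t|\to0$ in probability.

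*Step 4: convergence of $Z^k$.* Let $\Delta=\sup_{t\le T_R}|Y^k_t-Y^l_t|\le2R$. Itô's formula gives

$$E\int_0^{T_R}|Z^k_t-Z^l_t|^2dt\le E\Delta^2+2\,\|\Delta\|_{L^2}\,\Big\|\int_0^{T_R}|g^k_t-g^l_t|\,dt\Big\|_{L^2}.$$

The last norm is bounded, by (5.2), Lemma 5.2 and the energy inequality. By Step 3, $\|\Delta\|_{L^2}\to0$ as $k,l\to\infty$. ∎

### 5.3 End of the proof

Use the approximations of Section 3, with $\Lambda(\int Z\,dW)=Z$. In case (ii), $\xi\in L^2$ by (1.6).

In (3.2), the arguments of $f$ move by at most $k^{-2}$, the cutoffs lie in $[0,1]$, and $f_k$ vanishes for $|x|\ge2k$. The right-hand sides of the inequalities in (i) and (ii) are nonnegative and have gradients of at most linear growth. So every $f_k$ satisfies the same inequality as $f$, with $\ell$ replaced by $\ell+K_0$ for a constant $K_0$ independent of $k$. We rename this process $\ell$.

*Case (i).* For each $\nu$, the processes $Y^\nu$ and $M^\nu$ are bounded, so $Z^\nu\in{\rm BMO}$. Changing measure as in (5.4), now on all of $[0,T]$, gives

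$$a_j\cdot Y^\nu_t\le E^Q_t\Big[a_j\cdot\xi+\int_t^T(\ell_s+C|Y^\nu_s|)\,ds\Big].$$

By (1.6), the function $m(t)=\|\sup_{s\ge t}|Y^\nu_s|\|_\infty$ satisfies $m(t)\le K+\kappa C\int_t^Tm(s)\,ds$, with $K$ independent of $\nu$. By Gronwall's lemma, all the $Y^\nu$ satisfy (5.1) with one constant $\Xi$, after absorbing $C\Xi$ into $\ell$.

*Case (ii).* By Itô's formula, $\exp(a_j\cdot Y^\nu_t+\int_0^t\ell_s\,ds)$ is a local submartingale. For fixed $\nu$, the process $Y_t^\nu-E_t\xi$ is bounded. By Jensen's inequality, the local submartingale is dominated by a multiple of $E_te^{a_j\cdot\xi}$, so it is a true submartingale. Hence

$$a_j\cdot Y^\nu_t\le\Big\|\int_0^T\ell_s\,ds\Big\|_\infty+\log E_te^{a_j\cdot\xi}. \tag{5.6}$$

So all the $Y^\nu$ satisfy (5.1), with $C=\max_j|a_j|$ and $\Xi$ equal to $\kappa$ times the maximum over $j$ of the right-hand side.

*Passage to the limit.* In both cases, Propositions 3.2 and 5.4 give index processes $\nu^k\ge k$ and a pair $(Y,Z)$ such that

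- $Y^{\nu^k}\to Y$ uniformly in probability;
- $Z^{\nu^k}\to Z$ in $\mathbb L^2$ on each $[0,T_R]$.

Along a further subsequence, both converge a.e. By (3.3) and continuity of $f$, we then have $g^{\nu^k}\to f(\cdot,Y,Z)$ a.e. By (5.2), these drifts are uniformly integrable on $[0,T_R]$, so they converge there in $L^1(dt\otimes dP)$.

Almost surely, $T_R=T$ for large $R$. Thus $(Y,Z)$ solves (1.1). In case (i), $Y$ is bounded and $Z\in{\rm BMO}$ by Lemma 5.2. In case (ii), the bound (5.6) passes to the limit. ∎

## 6. Equilibria without the Markov property

The filtration is Brownian throughout this section.

### 6.1 Stochastic differential games

Player $i\in\{1,\dots,n\}$ chooses a progressive process $u^i$ with values in a compact metric space $U_i$. The drift $b(t,\omega,u)\in\mathbb R^d$ and the rewards $r^i(t,\omega,u)$ are bounded, progressive in $(t,\omega)$, and continuous in $u\in\prod_iU_i$. The terminal rewards $\xi^i$ are bounded. The payoffs are

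$$J^i(u)=E^u\Big[\xi^i+\int_0^Tr^i(t,u_t)\,dt\Big],\qquad \frac{dP^u}{dP}=\mathcal E\Big(\int b(t,u_t)\,dW_t\Big)_T.$$

Put $\mathcal H^i(t,z,u)=z^i\cdot b(t,u)+r^i(t,u)$. Let $\mathcal N(t,z)$ be the set of Nash equilibria of the static game with payoffs $\mathcal H^i(t,z,\cdot)$.

**Corollary 6.1.** *The game has a Nash equilibrium in each of the following cases.*

*(a) There is a measurable selection $\hat u(t,\omega,z)\in\mathcal N(t,\omega,z)$ such that $z\mapsto\mathcal H(t,z,\hat u(t,z))$ is continuous.*

*(b) The functions $b$ and $r^i$ are sums of terms each depending on one player's action, and mixed actions are allowed. That is, $U_i$ is replaced by the space of probability measures on it, and the coefficients are extended by integration.*

Markovian results of these two types are due to [HLP] and [BG], respectively.

*Proof.* We first find a square-integrable pair $(Y,Z)$ and a progressive process $u_t\in\mathcal N(t,Z_t)$ such that

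$$Y_t=\xi+\int_t^T\mathcal H(s,Z_s,u_s)\,ds-\int_t^TZ_s\,dW_s. \tag{6.1}$$

In case (a), apply Theorem A to $f(t,z)=\mathcal H(t,z,\hat u(t,z))$.

In case (b), $\mathcal H$ is affine in $u$, and $\mathcal N(t,z)$ is a product of sets of maximizers. It is nonempty, compact and convex, and is upper semicontinuous in $z$. By the measurable maximum theorem [AB, 18.19], it is a measurable correspondence with a measurable selection $\hat u$. Define $f$ as before.

The set $\mathcal H(t,z,\mathcal N(t,z))$ is compact, convex and upper semicontinuous in $z$. At $z=Z_t$ it therefore contains the set in (1.5). Theorem A gives $g_t\in\mathcal H(t,Z_t,\mathcal N(t,Z_t))$. Filippov's measurable implicit function theorem [AB, 18.17] then gives a progressive $u_t\in\mathcal N(t,Z_t)$ with $g_t=\mathcal H(t,Z_t,u_t)$.

Now let $v$ differ from $u$ only in the $i$th component, and put $W^v=W-\int b(t,v_t)\,dt$. By (6.1) and the static Nash property,

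$$Y^i_0\ge\xi^i+\int_0^Tr^i(t,v_t)\,dt-\int_0^TZ^i_t\,dW^v_t,$$

with equality if $v=u$. Since $dP^v/dP\in L^2$, we have $E^v(\int_0^T|Z_t|^2dt)^{1/2}<\infty$. So the stochastic integral has $P^v$-mean zero, and $J^i(v)\le Y_0^i=J^i(u)$. ∎

### 6.2 Incomplete markets

Let $d=2$. The only risky asset has price $dS=\lambda\,dt+dW^1$. Agent $i$ has risk tolerance $\delta_i>0$ and endowment $G^i$. The agent chooses $\pi\in{\rm BMO}$ to maximize

$$-E\exp\Big(-\frac1{\delta_i}\Big(G^i+\int_0^T\pi_t\,dS_t\Big)\Big).$$

An *equilibrium* is a process $\lambda\in{\rm BMO}$ for which optimal strategies exist and sum to zero. Existence was known under smallness-type conditions [KXZ] and for Markovian endowments [XZ]. We use the BSDE system of those papers.

**Corollary 6.2.** *An equilibrium exists for all bounded $\mathcal F_T$-measurable endowments and every horizon $T$.*

*Proof.* Put $p_i=\delta_i/\sum_j\delta_j$. Write $z^i=(\mu^i,\eta^i)$ and $\lambda=\sum_ip_i\mu^i$, and define

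$$f^i(z)=\tfrac12\lambda^2-\lambda\mu^i-\tfrac12(\eta^i)^2=\tfrac12(\lambda-\mu^i)^2-\tfrac12|z^i|^2.$$

Then $-f^i\le\frac12|z^i|^2$ and $p\cdot f\le0$. The vectors $-e_1,\dots,-e_n,p$ positively span $\mathbb R^n$. Theorem B(i), with $\xi^i=G^i/\delta_i$, gives a solution with $Z\in{\rm BMO}$. Hence $\lambda\in{\rm BMO}$.

For $\pi=\delta_i\vartheta\in{\rm BMO}$, direct computation gives

$$e^{-\xi^i-\int_0^T\vartheta\,dS}=e^{-Y^i_0}\,\mathcal E\Big(-\!\int(\vartheta+\mu^i)\,dW^1-\!\int\eta^i\,dW^2\Big)_T\,\exp\Big(\frac12\int_0^T(\vartheta+\mu^i-\lambda)^2dt\Big).$$

The stochastic exponential has mean one. So $\pi^i=\delta_i(\lambda-\mu^i)$ is optimal, and $\sum_i\pi^i=0$. ∎

## 7. Proof of Theorem D

We recall the definition from [BR]. Let $X$ be a Markov process with transition operators $P_{s,t}$, and let $G$ be the terminal function. A Borel function $u$ is a *decoupled mild solution* if there is a Borel function $v\ge0$ such that, for every starting point $(s,e)$, we have $E^{s,e}\int_s^T(u^2+v^2)(r,X_r)\,dr<\infty$ and

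$$\begin{aligned}
u(s,e)&=P_{s,T}G(e)+\int_s^TP_{s,r}[F(r,\cdot)](e)\,dr,\\
u^2(s,e)&=P_{s,T}[G^2](e)+\int_s^TP_{s,r}[(2uF-v^2)(r,\cdot)](e)\,dr,
\end{aligned} \tag{7.1}$$

where $F=f(\cdot,\cdot,u,v)$.

**The data.** Take $T=1/4$ and the Polish state space $\{0,1,2,\dots\}\times[0,1]^{\mathbb N}$. Let $S(x_1,x_2,\dots)=(x_2,x_3,\dots)$ and $\Sigma(m,x)=(m+1,Sx)$.

The process $X$ jumps from $e$ to $\Sigma e$ at rate one. Its generator $L\phi=\phi\circ\Sigma-\phi$ is bounded. So the martingale problem for $\partial_t+L$ is well posed [EK, Chapter 4], on the algebra of bounded Borel functions that are $C^1$ in time with bounded derivative.

Put $I_m=[T-2^{-m}T,\;T-2^{-m-1}T)$, let $\varepsilon_m$ be its length, and let $\psi(y)=2\operatorname{dist}(y,\mathbb Z)$. Define $G(m,x)=2m$ and

$$f(t,(m,x),y,z)=-(|z|\wedge4)+1_{I_m}(t)\,\psi\Big(x_1+\frac{y+z-2m-2}{\varepsilon_{m+1}}\Big).$$

The driver is bounded and continuous in $(y,z)$, and $G(X_T)\in L^2$. By Theorem A, the BSDE of [BR] has a solution for every starting point.

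**Reduction to a recursion.** Suppose that $(u,v)$ satisfies (7.1). Conditioning on the first jump gives

$$u(s,e)=\exp(s-T)\,G(e)+\int_s^T\exp(s-r)\,\big[u(r,\Sigma e)+F(r,e)\big]\,dr,$$

and the analogous identity for $u^2$. So, for every $e$, the function $u(\cdot,e)$ is absolutely continuous, and for a.e. $t$,

$$\partial_tu+Lu+F=0,\qquad \partial_t(u^2)+L(u^2)+2uF-v^2=0.$$

It follows that $v^2=L(u^2)-2uLu=(Lu)^2$.

We have $P_{s,T}G(m,x)=2m+2(T-s)$ and $-4\le F\le1$. So (7.1) gives $u(s,m,x)-2m\in[-\frac12,\frac34]$, and therefore $0<Lu<4$. Thus $v=Lu$, and the equation for $u$ becomes

$$\partial_tu(t,m,x)=-1_{I_m}(t)\,\psi\Big(x_1+\frac{u(t,m+1,Sx)-2m-2}{\varepsilon_{m+1}}\Big).$$

In particular, $u(\cdot,m+1,Sx)$ is constant on $[0,\inf I_{m+1}]$, which contains $I_m$. Hence the Borel functions $U_m(x)=(u(0,m,x)-2m)/\varepsilon_m$ satisfy

$$U_m(x)=\psi\big(x_1+U_{m+1}(Sx)\big)\qquad\text{for all }m\text{ and }x. \tag{7.2}$$

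**The contradiction.** Let $x_1,x_2,\dots$ be independent and uniform on $[0,1]$. For every constant $c$, the map $y\mapsto\psi(c+y)$ preserves the uniform law on $[0,1]$. Since $x_1$ is independent of $Sx$, equation (7.2) shows that every $U_m$ is uniform.

Iterating (7.2) gives

$$U_0(x)=\psi\Big(x_1+\psi\big(x_2+\cdots+\psi(x_m+U_m(S^mx))\cdots\big)\Big).$$

Here $U_m(S^mx)$ is uniform and independent of $(x_1,\dots,x_m)$. So the conditional law of $U_0$ given $(x_1,\dots,x_m)$ is uniform, for every $m$.

Thus $U_0$ is independent of the whole sequence $x$. Being a measurable function of $x$, it must be a.s. constant. This contradicts its uniform law. ∎
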